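\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm2}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\mfr}[1]{\mathfrak{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\invp}{[\tfrac{1}{p}]}
\newcommand{\vp}{\varphi}

\title{Extending abelian schemes and $F$-crystals up to stable isogeny}
\author{Claude}
\date{Autonomous unpublished manuscript}

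\begin{document}

\begin{abstract}
Let $X$ be a regular scheme of finite type over $\bb{Z}$ or over a perfect field. We prove that an abelian variety with good reduction in codimension one extends locally over $X$, once it is multiplied by an abelian scheme and changed by an isogeny. This carries Grothendieck's purity theorem over to positive and mixed characteristic. It rests on a stable converse to Mazur's inequality in families. By contracting curves in an affine Deligne-Lusztig variety, we show that the auxiliary factor is necessary. It follows that Poincar\'e reducibility and Katz's isogeny theorem fail over smooth surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

An affine Deligne-Lusztig variety parametrizes the lattices of a given Hodge type in a fixed isocrystal. Its non-emptiness is the converse to Mazur's inequality, established in \cite{KR03} and \cite{Gas10}. Finer properties are reached by letting the isocrystal move. Thus Takaya \cite{Tak22} proves equidimensionality by deforming an $F$-crystal over the perfection of a complete local ring, and he points out that a universal deformation is not available there. A basic question behind this is whether a family of isocrystals always comes from a family of lattices of the expected Hodge type. For instance, does an $F$-isocrystal with slopes in $[0,1]$ on a smooth variety come from a $p$-divisible group? Over a curve it does, by Katz's isogeny theorem (see \cite[Theorem 2.6.1]{Kat79} and \cite[\S 5]{KP21}). In higher dimension, the difficulty lies in codimension two.

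The geometric form of this problem goes back to Grothendieck. He proved in \cite[\S 4]{Gro66} that an abelian scheme on a regular base of characteristic zero extends across every closed subset of codimension at least two. Hence the criterion of N\'eron-Ogg-Shafarevich holds over such bases. He also observed that the statement is false in characteristic $p$. In mixed characteristic it was asserted in \cite[Chapter V, \S 6]{FC90} and disproved by Raynaud and Gabber (see \cite[\S 6]{dJO97}). Vasiu and Zink \cite{VZ10} proved it under a restriction on the ramification.

These counterexamples are quotients of abelian schemes that do extend, so they leave open what happens up to isogeny. For constant Newton polygon, the extension of $p$-divisible groups up to isogeny was obtained in \cite{OZ02}. The general case reappears in the conjecture of Krishnamoorthy and P\'al that local systems of rank two come from abelian schemes on a dense open subset. They note in \cite[\S 1]{KP21} that they know of no example in which it is necessary to shrink the base.

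We settle the local problem, with no condition on the Newton polygon or the ramification.

\begin{thm2}\textup{(Theorem \ref{thm:main})}
Let $X$ be a connected regular scheme of finite type over $\bb{Z}$ or over a perfect field of characteristic $p$. For an abelian variety $A$ over the function field of $X$, the following are equivalent.
\begin{enumerate}[(a)]
\item $A$ has good reduction at every point of codimension one.
\item \'Etale locally on $X$, there are abelian schemes $B$ and $B'$ such that $A\times B$ is isogenous to $B'$ over the function field.
\end{enumerate}
In characteristic $p$, one may use the Zariski topology in \textup{(b)}.
\end{thm2}

If a prime $\ell$ is invertible on $X$, condition (a) says that $T_\ell A$ is unramified on $X$. So this is a N\'eron-Ogg-Shafarevich criterion in every dimension. The question on isocrystals has the same answer: locally on a smooth variety, an $F$-isocrystal with slopes in $[0,1]$ comes from a $p$-divisible group after one adds the isocrystal of an abelian scheme (Theorem \ref{thm:isoc}). Over the perfection there is a version for any range of slopes (Corollary \ref{cor:mazur}). The auxiliary factor cannot be removed from any of these statements.

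\begin{thm2}\textup{(Theorem \ref{thm:counter})}
For every prime $p$ and every $c\geq 1$, there are a smooth surface $X$ over $\ov{\bb{F}}_p$, a closed point $x$ and an abelian scheme $A$ of relative dimension two over $X\smallsetminus\{x\}$ with the following properties.
\begin{enumerate}
\item No abelian scheme isogenous to a positive power of $A$ extends across $x$.
\item The $F$-isocrystal of $A$ extends to $X$, but near $x$ it has no locally free lattice with Hodge slopes in $[-c,c]$.
\end{enumerate}
Both assertions remain true over the complete local ring at $x$.
\end{thm2}

In particular, over a surface the rank and the Newton slopes give no bound at all for the Hodge slopes that a lattice must have. The two theorems together produce an abelian scheme over $\ov{\bb{F}}_p[[s,t]]$ whose generic fiber is not simple, although it has no nonzero proper abelian subscheme (Corollary \ref{cor:poincare}).

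Let us explain the arguments. Good reduction in codimension one yields a finitely generated Dieudonn\'e or Breuil-Kisin module $M$, which becomes projective after inverting $p$. We want a free resolution of $M$ that carries a Frobenius and splits compatibly with it after inverting $p$. Factor a power of $p$ on $M$ through a free filtered module. The Frobenius twist of this factorization is a second factorization, and the missing Frobenius is an isomorphism between the two. We show that such an isomorphism exists after a fixed enlargement, by means of the matrix in Whitehead's lemma. The resolution stops because the base is regular. Its odd terms give $B$ and its even terms give $B'$.

For the counterexample, we take a long chain of projective lines in the affine Deligne-Lusztig variety that uniformizes the supersingular locus of a Hilbert modular surface. The chain contracts to a quotient singularity, and $X$ is a smooth cover of it. A locally free lattice on $X$ is constant along the chain, whereas the universal lattice travels a long way in the Bruhat-Tits tree. The monodromy of the ordinary locus forces the two lattices to stay close, which is a contradiction.

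Section \ref{sec:1} constructs the resolution over an abstract ring with Frobenius. Section \ref{sec:2} applies it to $F$-isocrystals, and Section \ref{sec:3} to $p$-divisible groups in mixed characteristic. Section \ref{sec:4} contains the counterexample. In Section \ref{sec:5}, we prove the extension theorem and draw the consequences.

\section*{Notation}

Throughout, $p$ is a prime and $k$ is a perfect field of characteristic $p$. An $F$-crystal over a perfect ring $R$ is a finite projective $W(R)$-module $L$ with a semilinear automorphism $F$ of $L\invp$. It has Hodge slopes in $[a,b]$ if $p^bL\subset FL\subset p^aL$. We write $D(G)$ for the covariant Dieudonn\'e crystal of a $p$-divisible group or an abelian scheme, and also for its value on a given lift of the base. All $F$-isocrystals on smooth varieties are convergent.

\section{Stable resolutions of Frobenius modules}\label{sec:1}

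This section is linear algebra. Its result is Theorem \ref{thm:resolution}, which will be used in both equal and mixed characteristic.

\subsection{Modules of bounded height}

We fix a regular Noetherian domain $S$ of finite Krull dimension in which $p\neq 0$, a flat ring endomorphism $\vp$ of $S$, and a nonzero element $\xi\in S$ such that $S\invp/\xi$ is regular or zero.

\begin{defi}
A \textit{$\xi$-module} is a finitely generated $S$-module $M$ with linear maps $F\colon\vp^*M\to M$ and $V\colon M\to\vp^*M$ such that $FV=\xi$ and $VF=\xi$. It is a \textit{window} if $M$ is projective.
\end{defi}

Since $\vp$ is flat, the kernel of a morphism of $\xi$-modules is a $\xi$-module. It is useful to forget that the source of $F$ is $\vp^*M$. A \textit{pair} $\cl{M}$ consists of finitely generated modules $M^0,M^1$ and maps $F\colon M^1\to M^0$ and $V\colon M^0\to M^1$ whose composites are $\xi$. Pairs are the finitely generated modules over a finite $S$-algebra. Let $\cl{P}_0$ be the pair $(S,S)$ with $(F,V)=(\xi,1)$, and let $\cl{P}_1$ be the pair $(S,S)$ with $(F,V)=(1,\xi)$. For $i=0,1$, we have
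\begin{equation}\label{eq:hom}
\Hom(\cl{P}_i,\cl{M})=M^i,\qquad \Hom(\cl{M},\cl{P}_{1-i})=(M^i)^\vee.
\end{equation}
A finite direct sum of copies of $\cl{P}_0$ and $\cl{P}_1$ is called a free pair.

\begin{lem}\label{lem:pair}
If $M^0\invp$ and $M^1\invp$ are projective, every surjection of pairs onto $\cl{M}$ splits after inverting $p$.
\end{lem}
\begin{proof}
The obstruction lies in an $\mathrm{Ext}^1$-group, which commutes with localization. By \eqref{eq:hom}, it suffices to show that $\cl{M}$ is a free pair after localizing at a prime not containing $p$. This is clear if $\xi$ becomes a unit. Otherwise, $\mathrm{coker}(F)$ is a module over the regular local ring $S/\xi$, and it has projective dimension at most one over $S$. So it is free over $S/\xi$ by the Auslander-Buchsbaum formula. Lifting a basis, we can write $M^0=T\oplus L$ with $F(M^1)=\xi T\oplus L$. Since $F$ is injective, $\cl{M}$ is free.
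\end{proof}

\subsection{Factorizations of a scalar}

\begin{defi}
Let $M$ be an $S$-module and $c\in S$. A \textit{factorization of $c$} on $M$ is a finite free module $N$ with maps $s\colon M\to N$ and $\pi\colon N\to M$ such that $\pi s=c$. It is \textit{full} if $\pi$ and $s^\vee\colon N^\vee\to M^\vee$ are surjective. Its \textit{enlargement} is the factorization of $c^2$ given by
\[\bigl(N^{\oplus 4},\ (cs,s,0,0),\ (\pi,0,0,0)\bigr).\]
\end{defi}

\begin{lem}\label{lem:whitehead}
Let $(N_1,s_1,\pi_1)$ and $(N_2,s_2,\pi_2)$ be full factorizations of $c$ on $M$ of the same rank. Then their enlargements are isomorphic.
\end{lem}
\begin{proof}
By fullness, there are maps $a,b\colon N_1\to N_2$ with $\pi_2a=\pi_1$ and $bs_1=s_2$. Put $N_i'=N_i^{\oplus 2}$, $s_i'=(cs_i,s_i)$ and $\pi_i'=(\pi_i,0)$. The map
\[\alpha=\begin{pmatrix}a&(s_2-as_1)\pi_1\\0&b\end{pmatrix}\colon N_1'\to N_2'\]
satisfies $\alpha s_1'=s_2'$ because $\pi_1s_1=c$. It satisfies $\pi_2'\alpha=\pi_1'$ because $\pi_2(s_2-as_1)=c-c=0$. By symmetry, there is $\beta\colon N_2'\to N_1'$ with $\beta s_2'=s_1'$ and $\pi_1'\beta=\pi_2'$. As in Whitehead's lemma,
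\[\theta=\begin{pmatrix}2\alpha-\alpha\beta\alpha&\alpha\beta-1\\1-\beta\alpha&\beta\end{pmatrix}
=\begin{pmatrix}1&\alpha\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-\beta&1\end{pmatrix}\begin{pmatrix}1&\alpha\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix}\]
is an isomorphism $N_1'\oplus N_2'\to N_2'\oplus N_1'$. The first expression shows that $\theta\circ(s_1',0)=(s_2',0)$ and $(\pi_2',0)\circ\theta=(\pi_1',0)$. As $N_1'$ and $N_2'$ are free of the same rank, this is an isomorphism of the enlargements.
\end{proof}

\subsection{The resolution}

\begin{prop}\label{prop:cover}
Let $M$ be a $\xi$-module such that $M\invp$ is projective. There are a window $N$ and morphisms of $\xi$-modules $\pi\colon N\to M$ and $s\colon M\to N$ such that $\pi$ is surjective and $\pi s$ is a power of $p$.
\end{prop}
\begin{proof}
Let $\cl{M}$ be the pair $(M,\vp^*M)$. By \eqref{eq:hom}, there is a surjection $\pi\colon\cl{N}\to\cl{M}$ from a free pair. By Lemma \ref{lem:pair}, there is $s\colon\cl{M}\to\cl{N}$ such that $c=\pi s$ is a power of $p$. By \eqref{eq:hom} again, generators of $M^\vee$ and $(\vp^*M)^\vee$ define a map from $\cl{M}$ to a free pair. We add this pair to $\cl{N}$, add this map to $s$, and extend $\pi$ by zero. Then $(N^0,s^0,\pi^0)$ and $(N^1,s^1,\pi^1)$ are full.

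Since $\vp$ is flat, $\vp^*$ commutes with duals of finitely generated modules. Hence
\[(\vp^*N^0,\vp^*s^0,\vp^*\pi^0)\quad\text{and}\quad(N^1,s^1,\pi^1)\]
are full factorizations of $c$ on $\vp^*M$, and they have the same rank. Replace $(\cl{N},s,\pi)$ by $(\cl{N}^{\oplus4},(cs,s,0,0),(\pi,0,0,0))$. Lemma \ref{lem:whitehead} now gives an isomorphism $\theta\colon\vp^*N^0\to N^1$ with $\theta\circ\vp^*s^0=s^1$ and $\pi^1\circ\theta=\vp^*\pi^0$. Then $N=(N^0,F\theta,\theta^{-1}V)$ is a window, and these two identities show that $s^0$ and $\pi^0$ are morphisms of $\xi$-modules.
\end{proof}

\begin{thm}\label{thm:resolution}
Let $M$ be a $\xi$-module such that $M\invp$ is projective. There are windows $N_1,N_2$ and an isomorphism $(M\oplus N_1)\invp\cong N_2\invp$ compatible with $F$ and $V$.
\end{thm}
\begin{proof}
We use induction on the projective dimension of $M$, which is finite. If it is zero, take $N_1=0$. Otherwise, let $M'$ be the kernel of the map $N\to M$ in Proposition \ref{prop:cover}. It has smaller projective dimension, and $N\invp\cong(M\oplus M')\invp$. By induction, $(M'\oplus N_1')\invp\cong N_2'\invp$ for some windows $N_1',N_2'$. Thus $(M\oplus N_2')\invp\cong(N\oplus N_1')\invp$.
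\end{proof}

\section{Isocrystals on smooth varieties}\label{sec:2}

We first obtain a stable converse to Mazur's inequality over the perfection. We then equip the auxiliary windows with connections when the slopes lie in $[0,1]$.

Let $X=\Spec(R)$ be connected and smooth over $k$, with function field $K$. Choose a $p$-adically complete smooth lift $S$ of $R$ over $W(k)$ and a lift $\vp$ of Frobenius. It is finite and flat. There is a Frobenius-equivariant embedding $S\subset W(R^\perf)$ in which $\bigcup_n\vp^{-n}(S)$ is dense. An $F$-isocrystal on $X$ is a finite projective $S\invp$-module $E$ with an integrable connection $\nabla$ and a horizontal isomorphism $F\colon\vp^*E\to E$.

\subsection{The converse to Mazur's inequality}

\begin{lem}\label{lem:lattice}
Let $h\geq0$ be an integer, and suppose that the generic slopes of $E$ lie in $[0,h]$. Then $(E,F)=(M\invp,F)$ for some $p^h$-module $M$.
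\end{lem}
\begin{proof}
This is the construction in \cite[\S 2.6]{Kat79}. Let $O\subset W(K^\perf)$ be the completion of $S_{(p)}$. The assumption gives a lattice in $E\otimes_SW(K^\perf)$ that is stable under $F$ and $V=p^hF^{-1}$. By density, it has a basis in $E\otimes_S\vp^{-n}(O)$ for some $n$. Its image under $F^n$ is again stable and has a basis in $E\otimes_SO$. Let $\Lambda$ be the $O$-span of this basis, and put $M=E\cap\Lambda$.

If $L$ is a finitely generated reflexive submodule with $L\invp=E$, then $L=E\cap(L\otimes_SO)$. So $p^aL\subset M\subset p^{-a}L$ for some $a$. By flatness, $\vp^*M=\vp^*E\cap\vp^*\Lambda$. Hence $F$ and $V$ restrict to maps between $\vp^*M$ and $M$.
\end{proof}

\begin{cor}\label{cor:mazur}
If the generic slopes of $E$ lie in $[0,h]$, there are $F$-crystals $N_1,N_2$ over $R^\perf$ with Hodge slopes in $[0,h]$ such that
\[\bigl(E\otimes_SW(R^\perf)\bigr)\oplus N_1\invp\cong N_2\invp.\]
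\end{cor}
\begin{proof}
Apply Theorem \ref{thm:resolution} with $\xi=p^h$ to the module in Lemma \ref{lem:lattice}, and extend scalars to $W(R^\perf)$.
\end{proof}

\subsection{Realization by $p$-divisible groups}

We need the following three theorems.
\begin{itemize}
\item The functor $D$ is an equivalence from $p$-divisible groups over $R$ to windows for $\xi=p$ with an integrable, topologically quasi-nilpotent connection for which $F$ and $V$ are horizontal (de Jong, \cite[Main Theorem 1]{dJ95}).
\item Over a perfect ring, $D$ is an equivalence from $p$-divisible groups to $F$-crystals with Hodge slopes in $[0,1]$ (Gabber, see \cite[Theorem 6.4]{Lau13}).
\item A finite locally free commutative group scheme embeds Zariski locally into an abelian scheme (Raynaud, see \cite[Th\'eor\`eme 3.1.1]{BBM82}).
\end{itemize}

\begin{thm}\label{thm:isoc}
Let $E$ be an $F$-isocrystal on a smooth $k$-variety whose generic slopes lie in $[0,1]$. Zariski locally, there are an abelian scheme $B$ and a $p$-divisible group $G$ such that $E\oplus D(B)\invp\cong D(G)\invp$.
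\end{thm}
\begin{proof}
We work on $X=\Spec(R)$ and shrink it freely around a given point. By Lemma \ref{lem:lattice} and Theorem \ref{thm:resolution}, there are windows with $E\oplus N_1\invp=N_2\invp$. After rescaling $N_2$, there is $n\geq1$ with
\begin{equation}\label{eq:sandwich}
p^nN_1\subset N_2\subset E\oplus N_1.
\end{equation}
Since $\vp^*E\cong E$, we may pull back both windows by $\vp$ without changing $n$.

Let $G_1$ be the $p$-divisible group over $R^\perf$ attached to $N_1$. After pulling back by a power of $\vp$, the group scheme $G_1[p^n]$ descends to $R$. After shrinking $X$, it embeds into an abelian scheme $B$ over $R$. The embedding induces a map
\[\bar{\iota}\colon N_1/p^n\to D(B)/p^n\]
compatible with $F$ and $V$. At first it is defined over $W_n(R^\perf)=\varinjlim_\vp S/p^n$. After a further pullback of all the data, it is defined over $S/p^n$. At each closed point it is an injection of free $W_n$-modules, so it remains injective modulo $p$. Therefore any linear lift $\iota\colon N_1\to D(B)$ is a split injection. Write $D(B)=\iota(N_1)\oplus Q$.

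Inside $E'=E\oplus D(B)\invp$, consider
\[N=(1\oplus\iota)(N_2)+p^nD(B)=(1\oplus\iota)(N_2)\oplus p^nQ.\]
The equality follows from the first inclusion in \eqref{eq:sandwich}, and it shows that $N$ is projective with $N\invp=E'$. The map $\iota$ commutes with $F$ and $V$ modulo $p^n$. Together with the second inclusion in \eqref{eq:sandwich}, this shows that $N$ is stable under $F$ and $V$. Thus $N$ is a window.

Choose $j\geq0$ with $\nabla N\subset p^{-j}N\otimes\Omega^1_S$. The Frobenius of $E'$ identifies $N'=(\vp^{j+1})^*N$ with a window in $E'$. Since $d\vp$ is divisible by $p$, the connection preserves $N'$, and modulo $p$ it is the canonical connection on a Frobenius pullback. So it is topologically quasi-nilpotent, and $N'=D(G)$ for some $G$.
\end{proof}

\section{Purity for $p$-divisible groups in mixed characteristic}\label{sec:3}

Let $R$ be a complete regular local ring of characteristic zero and of dimension $d\geq2$, with residue field $k$. Let $U\subset\Spec(R)$ be an open subset whose complement $Z$ has codimension at least two. We attach a finitely generated Breuil-Kisin module to a $p$-divisible group over $U$ and apply Theorem \ref{thm:resolution} to it.

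\subsection{Breuil-Kisin modules}\label{ssec:BK}

Choose regular parameters $x_1,\ldots,x_d$ none of which divides $p$. This is possible because $p$ has finitely many prime factors, and $x_i$ may be replaced by $x_i+x_j^n$ with $j\neq i$ and $n\geq2$. Put $S=W(k)[[x_1,\ldots,x_d]]$ and $\vp(x_i)=x_i^p$. Then $R=S/\xi$, where $\xi=p-f_0$ and $f_0$ has no constant term. The triple $(S,\vp,\xi)$ satisfies the assumptions of Section \ref{sec:1}, and $\xi$ is nonzero in $S/p$.

Let $\cl{O}$ be the $p$-adic completion of $S[1/\xi]$. Put $R_n=R[x_1^{1/p^n},\ldots,x_d^{1/p^n}]$, and let $R_\infty$ be the $p$-adic completion of $\bigcup_nR_n$. We use the following facts.
\begin{enumerate}[(P1)]
\item \'Etale $\vp$-modules over $\cl{O}$ are equivalent to $\bb{Z}_p$-local systems on $R_\infty\invp$ (see \cite[\S 3]{BS23}). For a $p$-divisible group $G$ over $R\invp$, let $\cl{D}(G)$ correspond to $(T_pG)^\vee$.
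\item Let $S'$ be $S$ or the $(p,\xi)$-adic completion of a localization $S[1/f]$. A $p$-divisible group $H$ over $S'/\xi$ has a contravariant prismatic Dieudonn\'e module $\mfr{M}(H)$. It is a finite projective $S'$-module with maps $F,V$ whose composites are $\xi$. The $p$-adic completion of $\mfr{M}(H)[1/\xi]$ is the \'etale $\vp$-module of $(T_pH)^\vee$. These constructions are compatible with change of $S'$ (see \cite[\S 4]{ALB23} and \cite[\S 3]{DLMS24}).
\item The functor $\mfr{M}$ is an anti-equivalence from $p$-divisible groups over $R$ to windows over $S$ (see \cite{Lau14} and \cite[\S 5.2]{ALB23}).
\end{enumerate}

Our choice of parameters ensures that nothing is lost in passing to $R_\infty$.

\begin{lem}\label{lem:faithful}
The functor $\cl{D}$ is fully faithful on $p$-divisible groups over $R\invp$.
\end{lem}
\begin{proof}
By \cite[Proposition 5.4.53]{GR03}, the rings $R_\infty\invp$ and $\bigcup_nR_n\invp$ have the same finite \'etale covers. So it suffices to see that $\pi_1(R_n\invp)\to\pi_1(R\invp)$ is surjective. Let $K\subset K_n$ be the fraction fields of the regular local rings $R\subset R_n$, and put $K'=K(\mu_{p^n})$.

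The prime $(x_i)$ has residue characteristic zero. Its inertia groups in $\mathrm{Gal}(K'K_n/K')\subset\mu_{p^n}^d$ are therefore equal to the $i$-th factor. Hence this Galois group is all of $\mu_{p^n}^d$ and is generated by inertia. A subextension of $K_n/K$ that is unramified over $R\invp$ thus lies in $K'\cap K_n=K$.
\end{proof}

The next lemma is a version in several variables of the Fitting ideal argument in \cite[Proposition 4.3]{BMS18}. See also \cite[\S 4]{DLMS24}.

\begin{lem}\label{lem:projective}
For every $\xi$-module $M$ over $S$, the module $M\invp$ is projective.
\end{lem}
\begin{proof}
Let $J$ be the first nonzero Fitting ideal of $M$. Then $J$ and $\vp(J)$ generate the same ideal of $S[1/\xi]$. The maximal ideals of $S\invp$ come from the points of the open unit polydisc over an algebraic closure of $W(k)\invp$. We must show that the zero set $\Sigma$ of $J$ in this polydisc is empty.

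In $W(k)\invp[[x_1,\ldots,x_d]]$, the element $\xi$ is a unit. If $J$ were contained in $(x_1,\ldots,x_d)$, it would be contained in every power of this ideal. So there is $g\in J$ with $g(0)\neq0$, and $\Sigma$ avoids a neighborhood of the origin.

Extend the Frobenius $\sigma$ of $W(k)$ to the algebraic closure, and put $\Phi(z)=(\sigma^{-1}(z_i^p))_i$. If $\xi(z)\neq0$, then $z\in\Sigma$ if and only if $\Phi(z)\in\Sigma$. Suppose that $\Sigma$ is not empty. Since every $\Phi$-orbit tends to the origin, there is $w\in\Sigma$ with $\Phi(w)\notin\Sigma$. Then $\xi(w)=0$.

Let $z$ satisfy $\Phi^n(z)=w$ with $n\geq1$, so that $\vp^n(f_0)(z)=p$. We have $\vp^n(f_0)\equiv f_0^{p^n}$ modulo $p\cdot(x_1,\ldots,x_d)$. If $f_0(z)$ were equal to $p$, this would give $\lvert\vp^n(f_0)(z)\rvert<\lvert p\rvert$. Hence $\xi(z)\neq0$. By induction on $n$, we get $\Phi^{-n}(w)\subset\Sigma$ for all $n$.

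In $g$, set $x_i=0$ whenever $w_i=0$, and divide by the largest possible power of $p$. The resulting series $g_1$ is nonzero modulo $p$. It vanishes at all solutions of the equations $x_i^{p^n}=\sigma^n(w_i)$, where $i$ runs over the indices with $w_i\neq0$. These equations define a finite flat algebra, with reduced generic fiber, over a finite extension of $W(k)$. So $g_1$ lies in the ideal that they generate. Its reduction therefore lies in $(x_1^{p^n},\ldots,x_d^{p^n})$ for every $n$, a contradiction.
\end{proof}

\subsection{Algebraization}

Let $G$ be a $p$-divisible group over $U$. By the purity of the branch locus, it extends over $R\invp$. We may thus assume that $Z\subset V(p)$, and regard $Z$ as a closed subset of $\Spec(S/p)$ of codimension at least two. Let $\mfr{U}$ be its complement there.

\begin{prop}\label{prop:algebraize}
There is a $\xi$-module $M$ with $M\otimes_S\cl{O}\cong\cl{D}(G)$.
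\end{prop}
\begin{proof}
Let $f\in S$ vanish on $Z$. By (P2), the group $G$ defines a projective module over the $\xi$-adic completion of $S[1/f]/p^n$, which agrees with $\cl{D}(G)/p^n$ after inverting $\xi$. Beauville-Laszlo gluing gives a projective module over $S[1/f]/p^n$. These modules are compatible as $f$ and $n$ vary. We obtain locally free sheaves $\cl{M}_n$ on the open subscheme $\mfr{U}$ of $\Spec(S/p^n)$, with maps $F,V$ and with $\cl{M}_{n+1}/p^n=\cl{M}_n$.

Put $M_n=H^0(\mfr{U},\cl{M}_n)$. Since $Z$ has codimension at least two, $M_1$ is finitely generated and torsion-free over $S/p$. By d\'evissage, every $M_n$ is finitely generated. By flat base change, the $M_n$ are $\xi$-modules. Let $I_n$ be the image of $M_n$ in $M_1$. Then $V(I_n)\subset\vp^*I_n$ and $I_n[1/\xi]=M_1[1/\xi]$.

We claim that $I=\bigcap_nI_n$ has the same rank as $M_1$. Choose a free submodule $L\subset M_1$ of full rank. Since $V$ is generically bijective, there is a nonzero $c\in S/p$ with $c\cdot\vp^*L\subset V(L)$. The ideal $\mfr{a}=\{a\in S/p\mid aL\subset I_n\}$ is nonzero. For $a\in\mfr{a}$, we have
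\[ac\cdot\vp^*L\subset V(aL)\subset\vp^*I_n.\]
By the flatness of Frobenius, this means that $c\,\mfr{a}\subset\mfr{a}^{[p]}$. Iteration gives $c^q\mfr{a}\subset\mfr{a}^{[q]}$, and hence $\mfr{a}\subset(\mfr{a}:c)^{[q]}$, for every power $q$ of $p$. By Krull's intersection theorem, $c\in\mfr{a}$. (This is the argument of \cite{HH90} that ideals of regular rings are tightly closed.) Thus $cL\subset I_n$ for all $n$, which proves the claim.

Put $M=\varprojlim M_n$. It is $p$-torsion-free and $p$-adically separated, and $M/p$ embeds into $M_1$. So $M$ is finitely generated, and it is a $\xi$-module because $\vp$ is finite free. Inverse limits are exact on finitely generated modules over a complete Noetherian local ring. Hence $M/p=I$.

The natural map $M\otimes_S\cl{O}\to\cl{D}(G)$ is therefore injective modulo $p$, and its cokernel $C$ modulo $p$ is a torsion module over the domain $\cl{O}/p$. Since $F$ induces $\vp^*C\cong C$, the annihilator $\mfr{b}\neq0$ of $C$ satisfies $\mfr{b}=\mfr{b}^{[p]}$. So $\mfr{b}$ is the unit ideal and $C=0$. Both sides are $p$-adically complete and $p$-torsion-free, so the map is an isomorphism.
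\end{proof}

\begin{thm}\label{thm:mixed}
For every $p$-divisible group $G$ over $U$, there are $p$-divisible groups $G_1,G_2$ over $R$ and an isogeny $G\times G_1\to G_2$ over $U$.
\end{thm}
\begin{proof}
Take $M$ as in Proposition \ref{prop:algebraize}. By Lemma \ref{lem:projective}, Theorem \ref{thm:resolution} applies to $M$. By (P3), the resulting windows are $\mfr{M}(G_1)$ and $\mfr{M}(G_2)$ for some $G_1,G_2$ over $R$. Thus $\cl{D}(G\times G_1)\invp\cong\cl{D}(G_2)\invp$. By Lemma \ref{lem:faithful}, there are homomorphisms in both directions between $G\times G_1$ and $G_2$ over $R\invp$ whose composites are a power of $p$. They extend to the normal scheme $U$ by Tate's theorem \cite[Theorem 4]{Tat67}.
\end{proof}

\section{Chains in an affine Deligne-Lusztig variety}\label{sec:4}

We now show that the stabilization is necessary. In this section, $k=\ov{\bb{F}}_p$.

\subsection{The supersingular locus of a Hilbert modular surface}

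Fix a real quadratic field in which $p$ is inert. Let $\cl{H}$ be the smooth surface over $k$ that classifies abelian surfaces with multiplication by its ring of integers, together with a polarization and a sufficiently deep level structure, both prime to $p$. For the universal abelian surface, $H^1(\cl{O})$ is a sum of two line bundles, which Frobenius exchanges. The two components of Frobenius are the partial Hasse invariants. We use the following facts from \cite{BG99}, \cite{KR99} and \cite{TX19}.
\begin{itemize}
\item The product of the partial Hasse invariants cuts out a reduced divisor with normal crossings, which is the supersingular locus. Its complement is the ordinary locus.
\item Each component of this divisor is a projective line of self-intersection $-2p$.
\item The perfection of the divisor is uniformized by connected components of $X_\mu(b)$, for the group $\mathrm{Res}_{\bb{Q}_{p^2}/\bb{Q}_p}\mathrm{GL}_2$, with $\mu=((1,0),(1,0))$ and $b$ basic.
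\end{itemize}

Let us recall the shape of $X_\mu(b)$. The supersingular isocrystal is $\mathbf{N}=\mathbf{N}_0\oplus\mathbf{N}_1$, with $F$ exchanging the two planes $\mathbf{N}_i$. The operator $\tau=p^{-1}F^2$ has slope zero on $\mathbf{N}_0$. A point $z$ of $X_\mu(b)$ is a Dieudonn\'e lattice $M_z=M_0\oplus M_1$, and it is determined by the inclusion $FM_1\subset M_0$ of colength one. At least one of these two lattices is $\tau$-stable. The irreducible components are obtained by fixing one of them to be a given $\tau$-stable lattice and letting the other move. In this way, the dual graph of each connected component of $X_\mu(b)$ is the Bruhat-Tits tree of $\mathrm{PGL}_2(\bb{Q}_{p^2})$.

Fix $c\geq1$ and put $n=12c+4$. Choose a chain $C=C_1\cup\cdots\cup C_n$ of components whose vertices form a geodesic. For $z\in C_i$, the class of $M_0$ is within distance one of the $i$-th vertex. If $z\in C_1$ and $z'\in C_n$, the corresponding classes are thus at distance at least $12c+1$. Consequently,
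\begin{equation}\label{eq:far}
\text{the inclusion } p^{6c}M_z\subset M_{z'} \text{ fails for some } z,z'\in C(k).
\end{equation}
Only finitely many elements of the uniformizing group move $C$ to a set that meets $C$. By deepening the level, we may therefore regard $C$ as a chain of curves in $\cl{H}$.

\subsection{The contraction}

By \cite{Art62}, the chain $C$ contracts to a normal point of a surface $\ov{\cl{H}}$. A normal surface singularity whose minimal resolution is a chain of smooth rational curves is toric, in every characteristic (see \cite[\S 2]{LN13}). So our singularity is \'etale locally $\bb{A}^2/\mu_m$, with $\mu_m$ acting freely outside the origin. Its order $m=m_n$ is determined by
\[m_0=1,\qquad m_1=2p,\qquad m_{i+1}=2p\,m_i-m_{i-1}.\]
Since $n$ is even, $m$ is prime to $p$. We obtain a smooth connected surface $X$, a closed point $x$ and a quasi-finite map $X\to\ov{\cl{H}}$ that sends $x$ to the singular point and is \'etale elsewhere.

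Let $A$ be the pullback of the universal abelian surface to $X\smallsetminus\{x\}$. Put $R=\widehat{\cl{O}}_{X,x}\cong k[[s,t]]$, and let $K$ be its fraction field. Resolving the closure of $X\smallsetminus\{x\}$ in $X\times_{\ov{\cl{H}}}\cl{H}$, we get a smooth surface $Y$, proper and birational over $X$, to which $A$ extends. The fiber $Y_x$ is connected. It maps onto $C$, because $R$ is a finite extension of the complete local ring of $\ov{\cl{H}}$. The scheme $Y_R=Y\times_X\Spec(R)$ is regular and integral, with function field $K$.

Let $M$ be the Dieudonn\'e module of $A$ over $Y_R^\perf$, and let $M_K$ be its value over $K^\perf$. Since $A_K$ is ordinary, $M_K=M^{(0)}\oplus M^{(1)}$, with summands of slopes $0$ and $1$.

\begin{lem}\label{lem:generic}
The Galois module $A[p](\ov{K})$ is irreducible. Up to the action of $\mathrm{GL}_e(\bb{Q}_{p^2})$, every lattice in $M_K^{\oplus e}\invp$ that is stable under $F$ and $V$ has the form $\bigoplus_{i=1}^ep^{a_i}F^{b_i}M_K$ with $a_i,b_i\in\bb{Z}$.
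\end{lem}
\begin{proof}
Choose a supersingular curve that meets $C$ and is not contained in $C$. Its image passes through the singular point, so some prime of $R$ of height one lies over its generic point, without ramification. At this prime, one partial Hasse invariant is a uniformizer and the other is a unit.

Write the Frobenius of $H^1(A_K,\cl{O})$ as $e_0\mapsto h_0e_1$ and $e_1\mapsto h_1e_0$. Its nonzero fixed vectors over $\ov{K}$ are the $ue_0+h_0u^pe_1$ with $u^{1-p^2}=h_0^ph_1$. The valuation of $h_0^ph_1$ is $1$ or $p$, hence prime to $p^2-1$. So the Galois group permutes the nonzero elements of $H^1(A_{\ov{K}},\bb{F}_p)$ transitively. This proves the first assertion.

The Tate module of the \'etale part of $A_K[p^\infty]$ is free of rank one over $\bb{Z}_{p^2}$. By what we have just shown, the Galois action generates the ring $\bb{Z}_{p^2}$. The polarization gives the same conclusion for the dual of the multiplicative part. A lattice stable under $F$ and $V$ is the sum of its parts of slope $0$ and $1$, and these correspond to Galois-stable lattices. It is therefore $(M^{(0)}\otimes\Lambda)\oplus(M^{(1)}\otimes\Lambda')$, where $\Lambda,\Lambda'$ are lattices in $\bb{Q}_{p^2}^e$ and the tensor products are over $\bb{Z}_{p^2}$. Choose a basis adapted to $\Lambda$ and $\Lambda'$, and note that $p^aF^bM_K=p^aM^{(0)}\oplus p^{a+b}M^{(1)}$.
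\end{proof}

On a smooth variety, restriction of $F$-isocrystals to a dense open subset is fully faithful, and it is an equivalence if the complement has codimension at least two (see \cite[Theorems 5.1 and 5.3]{Ked22}). So $D(A)\invp$ extends to an $F$-isocrystal $E$ on $X$, whose pullback to $Y$ is the isocrystal of the abelian scheme over $Y$.

\begin{thm}\label{thm:counter}
With the notation above, the following hold.
\begin{enumerate}
\item For $e\geq1$, the abelian variety $A_K^e$ is not isogenous to the generic fiber of an abelian scheme over $R$.
\item The pullback of $E$ to $R^\perf$ is not of the form $L\invp$ for an $F$-crystal $L$ with Hodge slopes in $[-c,c]$.
\end{enumerate}
\end{thm}
\begin{proof}
If either assertion fails, we obtain an $F$-crystal $L$ over $R^\perf$ and an isomorphism $L\invp\cong M^{\oplus e}\invp$ over $Y_R^\perf$. In case (2) we have $e=1$. In case (1) we use that an isogeny of generic fibers extends over the normal scheme $Y_R$ (see \cite[Chapter I, Proposition 2.7]{FC90}).

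We make two observations. First, an inclusion between locally free lattices holds over $Y_R^\perf$ as soon as it holds over $K^\perf$. Indeed, $W(B)\invp\cap W(K^\perf)=W(B)$ for a perfect subring $B\subset K^\perf$. Second, over $Y_x^\perf$ the isocrystal is identified both with $L_x\invp$ and, through $C$, with $\mathbf{N}^{\oplus e}$. An isomorphism of constant isoclinic isocrystals over a connected base is constant. So $L_x$ is a single lattice in $\mathbf{N}^{\oplus e}$, which is the fiber of $L$ at every point of $Y_x$.

In case (1), the lattice $L_K$ is stable under $F$ and $V$. By Lemma \ref{lem:generic} and the first observation, we may assume that $L=\bigoplus_ip^{a_i}F^{b_i}M$ over $Y_R^\perf$. By the second observation, $M_z$ does not depend on $z\in C(k)$. This contradicts \eqref{eq:far}.

In case (2), put $L'=\sum_{0\leq i,j\leq3}F^iV^jL_K$. If a semilinear automorphism $\Psi$ of a space of dimension $4$ preserves some lattice, then it preserves $\sum_{i\leq3}\Psi^i\Lambda$ for every lattice $\Lambda$ (see \cite[Lemma 9]{Zin01}). Hence $L'$ is stable under $F$ and $V$, and Lemma \ref{lem:generic} gives $L'=p^aF^bM_K$. The bound on the Hodge slopes gives $p^{6c}L'\subset L_K\subset L'$. By the two observations,
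\[p^{6c}\,p^aF^bM_z\subset L_x\subset p^aF^bM_{z'}\]
for all $z,z'\in C(k)$. This again contradicts \eqref{eq:far}.
\end{proof}

\section{Proof of the extension theorem}\label{sec:5}

It remains to pass from $p$-divisible groups to abelian schemes. We use the following answer to a question of Grothendieck.

\begin{prop}\label{prop:KP}\textup{(\cite[\S 6]{KP21})}
Let $U$ be a dense open subset of a locally Noetherian normal scheme $X$, and suppose that its complement has characteristic $p$. An abelian scheme over $U$ extends to $X$ if and only if its $p$-divisible group does.
\end{prop}

\begin{thm}\label{thm:main}
Let $X$ be a connected regular scheme of finite type over $\bb{Z}$ or over $k$, and let $A$ be an abelian variety over its function field. Then $A$ has good reduction at all points of codimension one if and only if, \'etale locally on $X$, there are abelian schemes $B,B'$ such that $A\times B$ is isogenous to $B'$ over the function field. In characteristic $p$, such $B$ and $B'$ exist Zariski locally.
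\end{thm}
\begin{proof}
By the criterion of N\'eron-Ogg-Shafarevich \cite{ST68}, good reduction passes to isogeny factors and descends along unramified extensions. This proves one implication. For the other, extend $A$ to an abelian scheme over an open subset $U$ whose complement has codimension at least two.

Suppose first that $X$ has characteristic $p$, so that it is smooth over a perfect field. By \cite[Theorem 5.1]{Ked22}, the isocrystal $D(A)\invp$ extends to $X$. By Theorem \ref{thm:isoc}, Zariski locally there are an abelian scheme $B$ and a $p$-divisible group $G$ over $X$ with $D(A\times B)\invp\cong D(G)\invp$ over $U$. By de Jong's theorem, a multiple of this isomorphism comes from an isogeny $(A\times B)[p^\infty]\to G$ over $U$. Let $B'$ be the quotient of $A\times B$ by its kernel. The $p$-divisible group of $B'$ is $G$, so $B'$ extends by Proposition \ref{prop:KP}.

Suppose now that $X$ is flat over $\bb{Z}$. By \cite[\S 4]{Gro66}, we may assume that $U$ contains $X_{\bb{Q}}$. Let $x$ be a closed point outside $U$, of residue characteristic $p$. Let $O$ be the strict henselization at $x$ and $R$ its completion. Theorem \ref{thm:mixed} gives $G_1,G_2$ over $R$ and an isogeny $A[p^\infty]\times G_1\to G_2$ over the preimage of $U$.

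The group $G_1\times G_1^\vee$ has a principal quasi-polarization. Over $\ov{\bb{F}}_p$, every principally quasi-polarized $p$-divisible group comes from a principally polarized abelian variety (see \cite[Theorem 1.6]{VW13}). The Serre-Tate theorem and Grothendieck's existence theorem thus give an abelian scheme $B$ over $R$ with $B[p^\infty]=G_1\times G_1^\vee$. As before, $A\times B$ has a quotient $B'$ with $p$-divisible group $G_2\times G_1^\vee$, and $B'$ extends over $R$ by Proposition \ref{prop:KP}.

Finally, choose a nonzero $f\in O$ such that $\Spec(O[1/f])$ maps to $U$. There is a finitely generated $O$-subalgebra $O'\subset R$ over which $B$ and $B'$ are defined, and such that the isogeny is defined over $O'[1/f]$. By Artin approximation \cite{Art69}, there is an $O$-algebra homomorphism $O'\to O$. We pull the data back along it and spread them out to an \'etale neighborhood of $x$.
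\end{proof}

Two familiar theorems therefore do not survive in dimension two. The first is Poincar\'e's complete reducibility.

\begin{cor}\label{cor:poincare}
There is an abelian scheme over $\ov{\bb{F}}_p[[s,t]]$ whose generic fiber is not simple, but which has no nonzero proper abelian subscheme and is not isogenous to a product of two nonzero abelian schemes.
\end{cor}
\begin{proof}
Take $A$, $R$ and $K$ as in Section \ref{sec:4}. The ordinary abelian variety $A_K$ is simple by Lemma \ref{lem:generic}. By Theorem \ref{thm:main}, it is an isogeny factor of the generic fiber of an abelian scheme $B$ over $R$. Choose $B$ of minimal dimension. By Theorem \ref{thm:counter}, $B_K$ is not simple. If $B$ had a nonzero proper abelian subscheme, then either this subscheme or the quotient would contradict minimality. The same applies to the factors of a product.
\end{proof}

The second is Katz's isogeny theorem.

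\begin{cor}
There are an integer $\lambda\geq0$ and an $F$-crystal over $\ov{\bb{F}}_p[[s,t]]$, in the sense of \cite{Kat79}, whose Newton slopes are everywhere at least $\lambda$, but which is not isogenous to an $F$-crystal with Frobenius divisible by $p^\lambda$.
\end{cor}
\begin{proof}
Take $E$ as in Theorem \ref{thm:counter} with $c=2$, and evaluate it on $S=W(\ov{\bb{F}}_p)[[s,t]]$. Its slopes lie in $[0,1]$ and have sum $2$. Finite projective modules over a regular local ring of dimension three with one regular parameter inverted are free, by \cite[Chapter I]{Gab81}. So $E$ has a free $S$-lattice. As in the proof of Theorem \ref{thm:isoc}, a high Frobenius pullback of this lattice is a crystal. It is an $F$-crystal for $p^\lambda F$ when $\lambda$ is large. An isogenous $F$-crystal with Frobenius divisible by $p^\lambda$ would be a free $F$-stable lattice in $E$. Its Hodge slopes would lie in $[0,2]$, contrary to Theorem \ref{thm:counter}.
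\end{proof}

\begin{rmk}
Theorem \ref{thm:main} is local on $X$. We have not proved that $B$ can be chosen over all of $X$, and our argument does not bound its dimension in terms of $\dim A$ and $\dim X$. Regularity enters through the flatness of Frobenius and the finiteness of the resolution, so normal bases would need another idea. Finally, we have shown that $B$ is necessary only in characteristic $p$. It would be interesting to know whether the chain of Section \ref{sec:4} also yields an example over a sufficiently ramified regular base of mixed characteristic.
\end{rmk}

\end{document}
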